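\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}_c}
\newcommand{\Ps}{\mathcal{P}_s}
\newcommand{\us}{\mathfrak{s}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\title{Amplitude equations and the noise-induced first-order transition for the stochastic Swift--Hohenberg equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

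\begin{document}
\maketitle

\begin{abstract}
We determine how weak additive space-time white noise changes the bifurcation of the isotropic Swift--Hohenberg equation on arbitrarily large domains in two and three dimensions.

We prove the prediction of Brazovskii (1975) and Swift and Hohenberg (1977) that, in the weak noise limit, the continuous onset of rolls is replaced by a discontinuous transition. The free energy of the invariant measure converges to Brazovskii's formula, and the limiting mean square of the solution jumps at an explicit threshold. Below the threshold the rescaled solution converges locally to a Gaussian random wave. Above it, every local limit is a straight roll, with amplitude bounded away from zero, plus an independent random wave. We also justify an amplitude equation with memory for the dynamics.

The difficulty is that a whole sphere of wave vectors is critical. The main new tool shows that noisy observations of negligible entropy already determine the local fourth cumulant of the field.
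\end{abstract}

\section{Introduction}

Close to a change of stability, a pattern forming system is usually governed by a simple equation for the amplitude of its critical modes \cite{CH}. In the presence of noise, the main purpose of such an amplitude or modulation equation is to tell what becomes of the bifurcation.

On bounded domains this is well understood. The amplitude solves a stochastic ordinary differential equation \cite{BMS}, which also describes the invariant measure \cite{BH}. Yuan and Bl\"omker \cite{YB} carried the approximation over to multiplicative $\alpha$-stable noise, and named additive noise and unbounded domains among the directions to pursue. On large or unbounded domains in one dimension, Gaussian white noise leads to a stochastic Ginzburg--Landau equation; see Bl\"omker, Hairer and Pavliotis \cite{BHP} and Bianchi, Bl\"omker and Schneider \cite{BBS}. There the noise only forces the amplitude and does not alter the nonlinearity \cite{BB}. In higher dimensions, anisotropic models are studied in \cite{FGST} and, for spatially regular noise, in \cite{LS}.

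In all these works finitely many wave vectors become critical. This excludes the equation that Swift and Hohenberg \cite{SH} proposed for thermal fluctuations at the onset of convection, and which we study here:
\begin{equation}\label{SH}
du=\big[-(1+\Delta)^2u+\nu\ep^2u-u^3\big]dt+\sigma\ep^{3/2}dW,\qquad x\in(\R/L\mathbb{Z})^d,\quad d\in\{2,3\}.
\end{equation}
The noise $\partial_tW$ is white in space and time, $\ep$ is small, and $L\gg\ep^{-1}$ is arbitrary. All wave vectors of length one lose stability at $\nu=0$. Without noise, rolls of amplitude about $\ep\sqrt{4\nu/3}$ bifurcate continuously from zero.

Brazovskii \cite{Br} and Swift and Hohenberg \cite{SH} predicted that noise changes the type of this bifurcation. Rolls should appear only at a positive value of $\nu$, and with a jump. Their argument is a self-consistent Gaussian (Hartree) approximation, supported by estimates of individual diagrams. In the notation below it puts the threshold at $2.03\,(3\gamma)^{2/3}$; see \cite[(2.14)]{HS}. This \emph{fluctuation-induced first-order transition} has been reported in diblock copolymers \cite{BRFG} and in Rayleigh--B\'enard convection \cite{OA}. To our knowledge it has not been proved.

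Our main result, Theorem \ref{MR}, proves the prediction in the limit $\ep\to0$. It gives the free energy for every $\nu$, the threshold
\[
\nu_c=2^{-1/6}3^{3/4}(3\gamma)^{2/3}=2.0308\ldots\,(3\gamma)^{2/3},
\]
and the local structure of the invariant measure on both sides of it. No ansatz for the pattern is assumed. As in the Lebowitz--Penrose theorem on the van der Waals transition \cite{LP}, the discontinuity is a property of the limit. We make no claim about singularities at fixed $\ep>0$. Our second result, Theorem \ref{AE}, justifies the corresponding amplitude equation. It is a form of the dynamical Hartree approximation used in physics \cite{GIC,MS}.

The obstacle is that the nonlinearity is not a small perturbation near $\nu_c$, and that the invariant measure is not log-concave. Gaussian trial states bound the free energy from above, but one has to exclude every non-Gaussian competitor. To this end we condition on very noisy observations of the field. This way of decomposing a measure is due to Eldan \cite{El}, in the form given by El Alaoui and Montanari \cite{EM}. The new point is that, for $d\ge2$, the local fourth cumulant hardly changes when a random wave is added to the field. It can therefore be read off from the observations, and is carried by the conditional mean alone. A related Gaussian smoothing of multilinear forms appears in Lata{\l}a's work \cite{La}. The conditional mean is then handled by a sharp inequality for the Helmholtz equation, and the fluctuations by the Golden--Thompson inequality.

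Section 2 contains the assumptions and tools. Section 3 states and proves the main results. Section 4 describes the resulting bifurcation diagram, and Section 5 lists open problems.

\section{Assumptions and analysis tools}

We work under the following assumptions.

\medskip
\noindent\textbf{(A1)} (Domain) $\Lambda=(\R/L\mathbb{Z})^d$ with $d\in\{2,3\}$, and $L=L(\ep)$ satisfies $\ep L\to\infty$ as $\ep\to0$.

\smallskip
\noindent\textbf{(A2)} (Noise and parameters) $W$ is a standard cylindrical Wiener process on $L^2(\Lambda,dx)$. The numbers $\sigma>0$ and $\nu\in\R$ do not depend on $\ep$.
\medskip

Limits refer to $\ep\to0$ unless stated otherwise, and constants $C$ do not depend on $\ep$. All norms are normalized by the volume:
\[
\av{f}=L^{-d}\int_\Lambda f\,dx,\qquad \|f\|_p=\av{|f|^p}^{1/p},\qquad \|f\|=\|f\|_2,\qquad \tn{f}=\big(\E\|f\|_4^4\big)^{1/4}.
\]
From now on $L^2(\Lambda)$ carries the scalar product $\av{fg}$, and $\hat f(k)=\av{fe^{-ik\cdot x}}$ for $k\in\Lambda^*=(2\pi/L)\mathbb{Z}^d$. Let $\Sp\subset\R^d$ be the unit sphere and $\us$ its uniform probability measure. Since $d\ge2$,
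\begin{equation}\label{sphere}
\us(\Sp-k)=0\qquad\text{for every }k\ne0.
\end{equation}
This is the property that fails in one dimension. The \emph{spectral measure} $\omega$ of a stationary field $f$ is defined by $\E f(x)f(0)=\int e^{ik\cdot x}\omega(dk)$. Berry's \emph{random wave} $B$ is the centered stationary Gaussian field on $\R^d$ with spectral measure $\us$ \cite{Be}.

We put
\[
\A=\ep^{-2}(1+\Delta)^2,\qquad \lambda_k=\ep^{-2}(1-|k|^2)^2,\qquad N=\frac{2\ep L^d}{\sigma^2},\qquad \gamma=\frac{\pi\sigma^2|\Sp|}{4(2\pi)^d},
\]
where $|\Sp|$ is the surface area. With $u(t,x)=\ep v(T,x)$ and $T=\ep^2t$, equation \eqref{SH} becomes
\begin{equation}\label{v}
dv=[-\A v+\nu v-v^3]\,dT+\sqrt{2/N}\,d\tilde W,
\end{equation}
where $\tilde W$ is standard cylindrical for the normalized scalar product. As $d\le3$, the stochastic convolution is continuous. After subtracting it, monotonicity gives a unique global solution for initial data in $L^2(\Lambda)$.

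For $r>0$ let $\mu_r$ be the centered Gaussian measure with covariance $N^{-1}(\A+r)^{-1}$. Equation \eqref{v} is a gradient system, and its invariant measure is the Gibbs measure (see \cite{DZ})
\begin{equation}\label{Gibbs}
P_\nu(dv)=\frac1{Z_r(\nu)}\exp\Big(-N\Big[\frac14\|v\|_4^4-\frac{\nu+r}2\|v\|^2\Big]\Big)\mu_r(dv).
\end{equation}
It is translation invariant and does not depend on $r$. We use only the formula \eqref{Gibbs}.

We write $H(P|\mu)$ for the relative entropy. Besides its chain rule, we need three classical facts.

\medskip
\noindent\textbf{(T1)} (Variational principle \cite{DE}) If $f$ is nonnegative or $P$-integrable, then $\int f\,dP\le H(P|\mu)+\log\int e^fd\mu$. For $f$ bounded above, equality holds when $P$ is proportional to $e^f\mu$.

\smallskip
\noindent\textbf{(T2)} (Talagrand \cite{Ta}) Let $\mu$ be Gaussian on a Euclidean space, with covariance at most $c\,\mathrm{Id}$. Then for every $P$ there is a coupling $(z,g)$ of $P$ and $\mu$ with $\E\|z-g\|^2\le2cH(P|\mu)$.

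\smallskip
\noindent\textbf{(T3)} (Golden--Thompson \cite[Chapter 8]{Si}) For a bounded real function $V$ and $\tau>0$, we have $\tr e^{-\tau(\A+V)}\le\tr(e^{-\tau\A}e^{-\tau V})$.
\medskip

The first lemma counts the modes near the critical sphere.

\begin{lemma}\label{count}
Let $f$ be piecewise continuous on $[0,\infty)$ with $|f(\lambda)|\le C/(1+\lambda)$, and let $\chi$ be bounded and continuous on $\R^d$. Then
\[
\frac1N\sum_{k\in\Lambda^*}f(\lambda_k)\chi(k)\longrightarrow\frac\gamma\pi\int_\R f(s^2)\,ds\int\chi\,d\us .
\]
\end{lemma}

\begin{proof}
Let $[p]$ be the point of $\Lambda^*$ nearest to $p\in\R^d$. The sum equals $(L/2\pi)^d\int f(\lambda_{[p]})\chi([p])\,dp$. After the substitution $p=\sqrt{1+\ep s}\,\theta$ with $\theta\in\Sp$, the left-hand side becomes
\[
\frac\gamma\pi\int_{-1/\ep}^\infty\int f(\lambda_{[p]})\chi([p])\,(1+\ep s)^{d/2-1}\,\us(d\theta)\,ds .
\]
We have $|\ep^{-1}(|[p]|^2-1)-s|\le C(1+|s|)/(\ep L)$. By (A1), the integrand therefore converges almost everywhere to $f(s^2)\chi(\theta)$ and is dominated by $C(1+|s|)^{-3/2}$.
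\end{proof}

In particular the pointwise variance under $\mu_r$ satisfies $N^{-1}\sum_k(\lambda_k+r)^{-1}\to\gamma/\sqrt r$. Integrating in $r$ gives, locally uniformly in $V\in(0,\infty)$,
\begin{equation}\label{D}
D_\ep(V,r):=\frac1{2N}\sum_k\log\frac{\lambda_k+V}{\lambda_k+r}\longrightarrow\gamma\big(\sqrt V-\sqrt r\big).
\end{equation}

The second lemma singles out rolls among all critical patterns. For finite sums of plane waves in two dimensions this preference is a classical computation \cite{CH}. The identity behind \eqref{magic} is a physical space form of one used by Foschi \cite{Fo}.

\begin{lemma}\label{roll}
Let $U$ be a smooth stationary random field on $\R^d$ with $(1+\Delta)U=0$ and $\E U(0)^4<\infty$. Let $\omega$ be the spectral measure of $U^2$. Then
\[
\omega(\{0\})\le\tfrac23\,\E U(0)^4 .
\]
If $\E U(0)^2=\rho$ and $\E U(0)^4=\frac32\rho^2$, then $U$ has the law of $\sqrt{2\rho}\cos(\theta\cdot x+\varphi)$, where $\theta\in\Sp$ is random and $\varphi$ is uniform on $[0,2\pi)$ and independent of $\theta$.
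\end{lemma}

\begin{proof}
Take a radial $\chi\in C_c^\infty(\R^d)$ whose Fourier transform equals $1$ on $\Sp$. The mean value property gives $U=\chi*U$. Hence all derivatives of $U$ have finite fourth moments, and almost surely $U$ grows at most polynomially. Its Fourier transform is supported in $\Sp$. So the Fourier transform of $U^2$ is supported in $\{|k|\le2\}$, and so is $\omega$.

By stationarity $\E\operatorname{div}(U^3\nabla U)=0$, that is, $3\E[U^2|\nabla U|^2]=\E U^4$. Thus $\int|k|^2\omega(dk)=\E|\nabla(U^2)|^2=\frac43\E U^4$, and
\begin{equation}\label{magic}
\int\Big(1-\frac{|k|^2}4\Big)\omega(dk)=\frac23\,\E U(0)^4 .
\end{equation}
The integrand is nonnegative on the support of $\omega$, which proves the inequality.

Under the additional assumption, \eqref{magic} shows that the spectral measure $\omega-\rho^2\delta_0$ of $U^2-\rho$ is carried by $\{|k|=2\}$. So $(4+\Delta)(U^2-\rho)=0$ almost surely, which reads
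\[
U^2+|\nabla U|^2=2\rho .
\]
We may assume $\rho>0$. Then $U$ is not constant, so $\nabla U\neq0$ on some ball. There we can write $U=\sqrt{2\rho}\cos\psi$ with $\psi$ smooth and $\sin\psi\ne0$. The last display gives $|\nabla\psi|=1$, and the Helmholtz equation then gives $\Delta\psi=0$. Hence $0=\frac12\Delta|\nabla\psi|^2=|D^2\psi|^2$, and $\psi$ is affine. By analyticity $U=\sqrt{2\rho}\cos(\theta\cdot x+\varphi)$ on $\R^d$.

Finally, the law of $U$ is unchanged if we translate it by an independent uniform point of a ball. As the radius tends to infinity, the phase becomes uniform and independent of $\theta$.
\end{proof}

\section{Framework and main results}

Fix $k_\ep\in\Lambda^*$ with $\lambda_{k_\ep}\to0$. By (A1), the lattice point nearest to any unit vector will do. Consider a roll $m=a\cos\psi$, where $\psi=k_\ep\cdot x$, with mean square $\rho=a^2/2$. Add to it a Gaussian field $g$ of law $\mu_r$, whose variance is close to $n=\gamma/\sqrt r$. Up to a constant, the limiting free energy of this trial state is Brazovskii's function
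\begin{equation}\label{Phi}
\Phi_\nu(\rho,n)=\frac{\gamma^2}{2n}-\frac\nu2(\rho+n)+\frac38\rho^2+\frac32\rho n+\frac34n^2,\qquad\rho\ge0,\quad n>0 .
\end{equation}
Let $n_0$ be the positive root of $n^2(3n-\nu)=\gamma^2$. When $n^2(\nu-3n)=\gamma^2$ has positive roots, let $n_1$ be the smallest one. Define
\begin{equation}\label{star}
\nu_c=2^{-1/6}3^{3/4}(3\gamma)^{2/3},\qquad
(\rho_*,n_*)=\begin{cases}(0,\;n_0),&\nu\le\nu_c,\\[2pt] \big(\tfrac23(\nu-3n_1),\;n_1\big),&\nu>\nu_c.\end{cases}
\end{equation}

\begin{theorem}[First-order transition]\label{MR}
Assume (A1) and (A2), and let $v$ have the law $P_\nu$.
\begin{itemize}
\item[(i)] For all $\nu\in\R$ and $r>0$,
\[
-\frac1N\log Z_r(\nu)\longrightarrow\min\Phi_\nu-\gamma\sqrt r .
\]
The limit is differentiable in $\nu$ everywhere except at $\nu_c$.
\item[(ii)] For $\nu\ne\nu_c$ and $\delta>0$ there is $c>0$ such that, for small $\ep$,
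\[
P_\nu\big(\,\big|\|v\|^2-(\rho_*+n_*)\big|>\delta\big)\le e^{-cN}.
\]
At $\nu_c$ the function $\rho_*+n_*$ jumps upwards by $\frac13(1-3^{-1/2})\nu_c$, and $\rho_*$ jumps from zero to a positive value.
\item[(iii)] For $\nu<\nu_c$, the field $v$ converges in law in $L^2_{\rm loc}(\R^d)$ to $\sqrt{n_*}\,B$. For $\nu>\nu_c$, every sequence $\ep\to0$ has a subsequence along which $v$ converges in law in $L^2_{\rm loc}(\R^d)$ to
\[
\sqrt{2\rho_*}\cos(\theta\cdot x+\varphi)+\sqrt{n_*}\,B(x).
\]
Here $\theta$ is a random unit vector, $\varphi$ is uniform on $[0,2\pi)$, and $\theta,\varphi,B$ are independent.
\end{itemize}
\end{theorem}

\begin{remark}
Assumption (A1) puts no upper bound on $L$. By a diagonal argument, (iii) therefore also holds on the whole space, with $P_\nu$ replaced by any of its weak limit points as $L\to\infty$ at fixed $\ep$.
\end{remark}

For the dynamics, we expand the cubic term as
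\begin{equation}\label{cubic}
\begin{aligned}
(m+g)^3&=\big(3n+\tfrac34a^2\big)m+\big(3n+\tfrac32a^2\big)g+R(n),\\
R(n)&=\tfrac14a^3\cos3\psi+\tfrac32a^2g\cos2\psi+3a(g^2-n)\cos\psi+(g^3-3ng).
\end{aligned}
\end{equation}
Neglecting $R(n)$ and writing $\E|\hat g(T,k)|^2=N^{-1}q(T,\lambda_k)$ leads to the amplitude equation
\begin{equation}\label{amp}
\begin{gathered}
\partial_Ta=(\nu-3n)a-\tfrac34a^3,\qquad \partial_Tq(T,\lambda)=2(h-\lambda)q(T,\lambda)+2,\\
n(T)=\frac\gamma\pi\int_\R q(T,s^2)\,ds,\qquad h=\nu-3n-\tfrac32a^2 .
\end{gathered}
\end{equation}
We take $a(0)\in\R$ and a continuous $q(0,\cdot)$ with $0\le q(0,\lambda)\le C/(1+\lambda)$. Eliminating $q$ gives the memory equation
\[
n(T)=\frac\gamma\pi\,e^{2\int_0^Th}\int_\R e^{-2s^2T}q(0,s^2)\,ds+\gamma\sqrt{\frac2\pi}\int_0^T\frac{e^{2\int_\tau^Th}}{\sqrt{T-\tau}}\,d\tau .
\]
The kernel is integrable, so a contraction argument gives a unique local solution. It is global because $n\ge0$ and $h\le\nu$. On bounded time intervals, $q(T,\lambda)\le C/(1+\lambda)$.

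\begin{theorem}[Amplitude equation]\label{AE}
Assume (A1) and (A2). Let $(a,q)$ solve \eqref{amp}, let $v$ solve \eqref{v}, and let
\[
dg=(-\A+h(T))g\,dT+\sqrt{2/N}\,d\tilde W .
\]
Suppose that $(v(0),g(0))$ is independent of $\tilde W$, and that $g(0)$ is centered, stationary and Gaussian with $\E|\hat g(0,k)|^2=N^{-1}q(0,\lambda_k)$. Put $\mathcal R=v-a\cos(k_\ep\cdot x)-g$. If $\E\|\mathcal R(0)\|^2\to0$, then for every $T_0>0$
\[
\E\sup_{0\le T\le T_0}\|\mathcal R(T)\|^2\longrightarrow0 .
\]
Moreover, the spectral measure of $g(T)$ converges weakly to $n(T)\us$.
\end{theorem}

Both theorems are proved at the end of this section. We start with the minimization of $\Phi_\nu$.

\begin{lemma}\label{min}
The pair $(\rho_*,n_*)$ minimizes $\Phi_\nu$. For $\nu\neq\nu_c$ it is the only minimizer, it depends smoothly on $\nu$, and $\frac{d}{d\nu}\min\Phi_\nu=-\frac12(\rho_*+n_*)$. At $\nu_c$ it has the jumps stated in Theorem \ref{MR}(ii).
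\end{lemma}

\begin{proof}
For fixed $n$ the unique optimal $\rho$ is $\frac23(\nu-3n)_+$. The resulting function and its derivative are
\[
\Psi(n)=\frac{\gamma^2}{2n}-\frac{\nu n}2+\frac34n^2-\frac16(\nu-3n)_+^2,\qquad 2\Psi'(n)=|3n-\nu|-\frac{\gamma^2}{n^2}.
\]
If $4\nu^3\le243\gamma^2$, then $n_0$ is the only local minimum. Otherwise there are exactly two, $n_1<2\nu/9$ and $n_0>\nu/3$, and both are nondegenerate. In that case put $x_i=3n_i/\nu$. Then
\[
x_0^2(x_0-1)=x_1^2(1-x_1)=9\gamma^2/\nu^3<4/27,
\]
so that $x_1<2/3$ and $x_0<4/3$. Inserting these relations gives
\[
\Psi(n_0)-\Psi(n_1)=\frac{\nu^2}{12}\big[3(x_0^2+x_1^2)-4(x_0+x_1)+2\big].
\]
Along each branch, the derivative of the critical value with respect to $\nu$ is $-\frac12(\rho+n)$. Here $\rho+n$ equals $\nu x_0/3$ and $\nu(2-x_1)/3$, respectively. So the difference has derivative $\nu(2-x_0-x_1)/6>0$ and vanishes at most once.

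Now define $x_0,x_1$ by $x_0+x_1=1+3^{-1/2}$ and $x_0-x_1=b:=2^{1/2}3^{-3/4}$. Then $0<x_1<2/3$, and direct computation gives
\[
x_0^2+x_1^2=x_0^3+x_1^3=\tfrac23+\tfrac43\,3^{-1/2},\qquad x_0^2(x_0-1)=x_1^2(1-x_1)=\tfrac12b^3=9\gamma^2/\nu_c^3 .
\]
These are therefore the values belonging to $\nu_c$, and the bracket above vanishes for them. The jump of $\rho_*+n_*$ is $\nu_c(2-x_0-x_1)/3$, and that of $\rho_*$ is $2\nu_c(1-x_1)/3$.
\end{proof}

There is no spectral gap, so we split the modes with the help of a large integer $j$. Put
\[
\Sigma=\{k\in\Lambda^*:\lambda_k\le j^2\},\qquad M=\#\Sigma,\qquad \ell=j^{14},\qquad S=e^{\ell^2\Delta}.
\]
Let $\cN$ be the $M$-dimensional space of real functions with Fourier support in $\Sigma$. Let $\Pc$ be the orthogonal projection onto $\cN$, and $\Ps=\mathrm{Id}-\Pc$. Accordingly $\mu_r=\mu_r^c\otimes\mu_r^s$. Let $G$ be the centered Gaussian vector in $\cN$ with covariance $M^{-1}\mathrm{Id}$. Then $\E G(x)^2=1$ and $\tn G\le2$.

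The operator $S$ averages over distances of order $\ell$. We define the symmetric form
\begin{align*}
Q(f_1,f_2,f_3,f_4)=\av{f_1f_2f_3f_4}&-\av{S(f_1f_2)\,S(f_3f_4)}\\
&-\av{S(f_1f_3)\,S(f_2f_4)}-\av{S(f_1f_4)\,S(f_2f_3)},
\end{align*}
which is bounded by $4\prod_i\|f_i\|_4$. Its diagonal
\begin{equation}\label{Q}
Q(f):=Q(f,f,f,f)=\|f\|_4^4-3\|S(f^2)\|^2
\end{equation}
is the local fourth cumulant of $f$. The next lemma says that $Q$ hardly sees an independent random wave.

\begin{lemma}\label{blind}
There are numbers $\eta=\eta(\ep,j)$ with $\limsup_{\ep\to0}\eta\le Cj^{-7}$ for each fixed $j$, where $C$ does not depend on $j$, such that the following holds. If the random pair $(f_1,f_2)$ is independent of $G$, and $z$ is any $\cN$-valued random field, then
\[
\E|Q(f_1,f_2,G,z)|\le\eta\,\tn{f_1}\,\tn{f_2}\,\tn z .
\]
The field $z$ may depend on $f_1$, $f_2$ and $G$.
\end{lemma}

\begin{proof}
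Put $f=(\mathrm{Id}-S^2)(f_1f_2)$. The first two terms of $Q(f_1,f_2,G,z)$ add up to $\av{fGz}=\av{z\,\Pc(fG)}$. Hence $|Q(f_1,f_2,G,z)|\le\Xi\,\|z\|_4$, where
\[
\Xi=\|\Pc(fG)\|+\|S(f_1G)\|\,\|f_2\|_4+\|S(f_2G)\|\,\|f_1\|_4 .
\]
Let $\us_\ep$ be the uniform probability measure on $\Sigma$. The coefficients $\hat G(p)$, $p\in\Sigma$, are orthogonal with $\E|\hat G(p)|^2=1/M$. Taking the expectation over $G$ only, we get
\begin{align*}
\E_G\|\Pc(fG)\|^2&=\sum_k|\hat f(k)|^2\,\us_\ep(\Sigma-k)\le\eta_1^2\|f_1f_2\|^2,\\
\E_G\|S(f_iG)\|^2&=\sum_k|\hat f_i(k)|^2\int e^{-2\ell^2|k+p|^2}\us_\ep(dp)\le\eta_2^2\|f_i\|^2,
\end{align*}
with
\[
\eta_1^2=\sup_k\big(1-e^{-2\ell^2|k|^2}\big)^2\us_\ep(\Sigma-k),\qquad \eta_2^2=\sup_k\int e^{-2\ell^2|k+p|^2}\us_\ep(dp).
\]
By the Cauchy--Schwarz inequality the estimate holds with $\eta=\eta_1+2\eta_2$.

Now fix $j$. By Lemma \ref{count}, $\us_\ep\to\us$ weakly. The integrands in $\eta_2$ are bounded and Lipschitz uniformly in $k$, and $\us$ gives mass at most $C\delta$ to any ball of radius $\delta$. Hence $\limsup\eta_2^2\le C/\ell$.

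It remains to show $\eta_1\to0$. For small $\ep$ only $|k|\le3$ contributes, so we may assume that maximizers converge to some $k$. If $k=0$, the first factor tends to zero. If $k\ne0$, the shifted sets eventually lie in any given closed neighbourhood of $\Sp-k$. Then the second factor tends to zero by weak convergence and \eqref{sphere}.
\end{proof}

For fixed $j$, Lemma \ref{count} also gives $M/N\to2\gamma j/\pi$. By a diagonal argument we can therefore choose $j=j(\ep)\to\infty$ so slowly that
\begin{equation}\label{j}
\eta\le Cj^{-7},\qquad M\le CjN,\qquad j\le\ep^{-1/2}.
\end{equation}
We keep this choice from now on. Lemma \ref{count} and monotonicity in $j$ show that the pointwise variance under $\mu_r^s$ tends to zero:
\begin{equation}\label{tail}
\frac1N\sum_{k\notin\Sigma}\frac1{\lambda_k+r}\longrightarrow0 .
\end{equation}

The following decomposition is the central step. It uses nothing about the field except two a priori bounds.

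\begin{lemma}\label{dec}
Let $v$ be a random field with law $P$, depending on $\ep$, such that $\tn v\le C$ and $H(P|\mu_r)\le CN$. On an extended probability space there is a $\sigma$-field $\F$ such that $m=\E[v|\F]$ satisfies $v-m\in\cN$ and
\begin{gather}
\E\|\Ps m\|^2\to0,\label{d1}\\
\E Q(v)-\E Q(m)\to0,\label{d2}\\
\frac1NH(P|\mu_r)\ge\frac r2\,\E\|m\|^2+\frac1N\,\E H(\zeta|\mu_r^c)-o(1).\label{d3}
\end{gather}
Here $\zeta$ is the conditional law of $v-m$ given $\F$.
\end{lemma}

\begin{proof}
Let $G_1,G_2,\dots$ be independent copies of $G$, independent of $v$. Define
\[
Y_i=v+j^2G_i,\qquad \F_i=\sigma(\Ps v,Y_1,\dots,Y_i),\qquad m_i=\E[v|\F_i].
\]
Then $\Ps m_i=\Ps v$, $\tn{m_i}\le C$ and $\tn{Y_i}\le Cj^2$. The inequality $y^4-x^4-4x^3(y-x)\ge\frac13(y-x)^4$ and the martingale property give
\[
\tn{m_{i+3}-m_i}^4\le3\big(\tn{m_{i+3}}^4-\tn{m_i}^4\big).
\]
Summing over $i=0,3,\dots,3(j-1)$, we find a deterministic $i\le3j$ with
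\begin{equation}\label{pigeon}
\tn{m_{i+3}-m_i}\le Cj^{-1/4}.
\end{equation}
We set $\F=\F_i$ and $m=m_i$.

\emph{Proof of \eqref{d1}.} Apply (T1) to $\frac14Nj^2\|\Ps v\|^2$. Since $\lambda_k>j^2$ outside $\Sigma$,
\[
\frac{Nj^2}4\,\E\|\Ps v\|^2\le CN-\frac12\sum_{k\notin\Sigma}\log\Big(1-\frac{j^2}{2(\lambda_k+r)}\Big)\le CN+\frac{j^2}2\sum_{k\notin\Sigma}\frac1{\lambda_k+r}.
\]
Now use \eqref{tail}.

\emph{Proof of \eqref{d2}.} Put $z=v-m_{i+3}\in\cN$. Let each of $f_1,f_2,f_3$ be either $v$ or $m$. For $p=1,2,3$ put $f_p'=Y_{i+p}$ in the first case and $f_p'=m$ in the second. The $f_p'$ are $\F_{i+3}$-measurable and $\E[z|\F_{i+3}]=0$. Hence
\[
\E Q(f_1',f_2',f_3',z)=0 .
\]
We pass from $(f_1,f_2,f_3)$ to $(f_1',f_2',f_3')$ one argument at a time. Step $p$ either changes nothing or adds $j^2G_{i+p}$ to the $p$-th argument. The other two of the first three arguments are jointly independent of $G_{i+p}$ and have norm $\tn\cdot\le Cj^2$. Lemma \ref{blind} and \eqref{j} therefore give
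\[
|\E Q(f_1,f_2,f_3,z)|\le Cj^6\eta\le C/j .
\]
By \eqref{pigeon} it follows that $|\E Q(f_1,f_2,f_3,v-m)|\le Cj^{-1/4}$. By multilinearity and symmetry, $Q(v)-Q(m)$ is a sum of four terms $Q(f_1,f_2,f_3,v-m)$. This proves \eqref{d2}.

\emph{Proof of \eqref{d3}.} Let $P_0$ and $P_i$ be the conditional laws of $\Pc v$ given $\F_0$ and $\F_i$. The chain rule gives
\[
H(P|\mu_r)\ge\E H(P_0|\mu_r^c)=\E H(P_i|\mu_r^c)-I,
\]
where $I$ is the mutual information of $\Pc v$ and $(\Pc Y_p)_{p\le i}$, conditional on $\Ps v$. It is at most the expected relative entropy of the law of $(\Pc Y_p)_{p\le i}$ given $v$, with respect to any fixed measure. Choosing the law of $(j^2G_p)_{p\le i}$, we obtain
\[
I\le\frac{iM}{2j^4}\,\E\|\Pc v\|^2\le CNj^{-2}.
\]
Finally, $P_i$ is the translate by $\Pc m$ of the centered measure $\zeta$. Therefore
\[
H(P_i|\mu_r^c)=H(\zeta|\mu_r^c)+\frac N2\|(\A+r)^{1/2}\Pc m\|^2\ge H(\zeta|\mu_r^c)+\frac{Nr}2\|\Pc m\|^2 .
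\]
Together with \eqref{d1} this proves \eqref{d3}.
\end{proof}

Next we bound the entropy needed to produce a given variance profile. For $b>\max(r,1/r)$ and $n\ge0$ let
\[
J_b(n)=\max_{1/b\le V\le b}\Big[\gamma\big(\sqrt V-\sqrt r\big)-\frac12(V-r)n\Big].
\]
This function is nonnegative, convex and Lipschitz. As $b\to\infty$ it increases to
\begin{equation}\label{J}
J(n)=\frac{\gamma^2}{2n}+\frac{rn}2-\gamma\sqrt r,\qquad J(0)=\infty .
\end{equation}

\begin{lemma}\label{GT}
Fix $b$. Uniformly over probability measures $\zeta$ on $\cN$ with finite second moments $n_\zeta(x)=\int z(x)^2\zeta(dz)$,
\[
\frac1NH(\zeta|\mu_r^c)\ge\av{J_b(Sn_\zeta)}-o(1).
\]
\end{lemma}

\begin{proof}
Let $V(x)\in[1/b,b]$ be the maximizer in the definition of $J_b(n_\zeta(x))$. Gaussian integration gives
\begin{align*}
-\log\int e^{-\frac N2\av{(V-r)v^2}}\mu_r(dv)&=\frac12\log\det\big(\mathrm{Id}+(\A+r)^{-1/2}(V-r)(\A+r)^{-1/2}\big)\\
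&=\frac12\int_0^\infty\tr\big(e^{-\tau(\A+r)}-e^{-\tau(\A+V)}\big)\frac{d\tau}\tau .
\end{align*}
To check the second equality, replace $V$ by $V_s=r+s(V-r)$. Both sides vanish at $s=0$ and have the derivative $\frac12\tr[(V-r)(\A+V_s)^{-1}]$, which is finite because $d\le3$.

The eigenfunctions $e^{ik\cdot x}$ of $\A$ have modulus one, so (T3) gives $\tr e^{-\tau(\A+V)}\le\av{e^{-\tau V}}\sum_ke^{-\tau\lambda_k}$. By Frullani's integral, the displayed quantity is thus at least $N\av{D_\ep(V,r)}$.

Now apply (T1) to $\zeta\otimes\mu_r^s$ and the function $-\frac N2\av{(V-r)v^2}$. The relative entropy of this measure with respect to $\mu_r$ is $H(\zeta|\mu_r^c)$. By \eqref{tail}, its second moment at $x$ is $n_\zeta(x)+o(1)$. With \eqref{D} we get
\[
\frac1NH(\zeta|\mu_r^c)\ge\Big\langle D_\ep(V,r)-\frac12(V-r)n_\zeta\Big\rangle-o(1)=\av{J_b(n_\zeta)}-o(1).
\]
Jensen's inequality gives $\av{J_b(n_\zeta)}\ge\av{J_b(Sn_\zeta)}$.
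\end{proof}

The last lemma describes the local limit of the conditional mean. Let $X$ be a uniform point of $\Lambda$, independent of everything else.

\begin{lemma}\label{local}
Let $m$ be random fields with $\tn m\le C$ and $\E\|\Ps m\|^2\to0$. Every sequence $\ep\to0$ has a subsequence along which $\Pc m(X+\cdot)$ converges in law in $C^\infty(\R^d)$ to a stationary solution $U$ of $(1+\Delta)U=0$, and $S(m^2)(X)$ converges in law to a random variable $\rho$. Along such a subsequence,
\begin{equation}\label{kurt}
\E\rho=\E U(0)^2,\qquad \frac32\,\E\rho^2\le\E U(0)^4\le\liminf\tn m^4 .
\end{equation}
\end{lemma}

\begin{proof}
The field $U_\ep=\Pc m(X+\cdot)$ is stationary. On $\Sigma$ we have $|1-|k|^2|\le\ep j\le\ep^{1/2}$. So every derivative of $U_\ep$ has bounded second moment, and $\E|(1+\Delta)U_\ep(x)|^2\le C\ep$. Sobolev embedding gives tightness in $C^\infty(\R^d)$, and every limit solves the Helmholtz equation. The variables $S(m^2)(X)$ are bounded in mean square, hence tight.

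As $\E\|\Ps m\|^2\to0$, we also have $m(X)\to U(0)$ in law, and $m(X+\cdot)\to U$ in law in $L^2_{\rm loc}$. Fatou's lemma gives the last inequality in \eqref{kurt}. Uniform integrability gives $\E U(0)^2=\lim\E\|m\|^2=\E\rho$.

Fix $\tau,b>0$. The function $\chi_b(y)=\max_{0\le c\le b}(2cy-c^2)$ is convex and Lipschitz, and for $y\ge0$ it increases to $y^2$ as $b\to\infty$. Once $\ell^2\ge\tau$, the semigroup property and Jensen's inequality give
\[
\E\chi_b\big(S(m^2)(X)\big)\le\E\chi_b\big(e^{\tau\Delta}(m^2)(X)\big).
\]
Cutting off the heat kernel of $\R^d$ outside a large ball changes $e^{\tau\Delta}(m^2)(X)$ by an amount that is uniformly small in mean. So this variable converges in law to $e^{\tau\Delta}(U^2)(0)$. It is also bounded in mean square. With $\omega$ the spectral measure of $U^2$, we obtain
\[
\E\chi_b(\rho)\le\E\big[e^{\tau\Delta}(U^2)(0)\big]^2=\int e^{-2\tau|k|^2}\omega(dk).
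\]
Letting $b,\tau\to\infty$ gives $\E\rho^2\le\omega(\{0\})$, and Lemma \ref{roll} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MR}]
We have $Z_{r'}(\nu)=e^{ND_\ep(r',r)}Z_r(\nu)$. By \eqref{D} it suffices to prove (i) for one value of $r$. We take $r=\gamma^2/n_*^2$, so that $\gamma/\sqrt r=n_*$ and $J(n_*)=0$. By \eqref{Phi} and \eqref{J},
\begin{equation}\label{PhiJ}
\Phi_\nu(\rho,n)-\gamma\sqrt r=J(n)+\frac38\rho^2+\frac32\rho n+\frac34n^2-\frac\nu2\rho-\frac{\nu+r}2n .
\end{equation}
Put $F_\ep=-N^{-1}\log Z_r(\nu)$. By (T1),
\begin{equation}\label{var}
F_\ep=\min_P\Big\{\frac1NH(P|\mu_r)+\int\Big[\frac14\|v\|_4^4-\frac{\nu+r}2\|v\|^2\Big]P(dv)\Big\},
\end{equation}
and the minimum is attained at $P_\nu$.

\emph{Step 1: upper bound.} Let $P$ be the translate of $\mu_r$ by $\sqrt{2\rho_*}\cos(k_\ep\cdot x)$. Then
\begin{gather*}
\frac1NH(P|\mu_r)=\frac{\lambda_{k_\ep}+r}2\rho_*,\qquad \int\|v\|^2dP\to\rho_*+n_*,\\
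\int\|v\|_4^4\,dP\to\frac32\rho_*^2+6\rho_*n_*+3n_*^2 .
\end{gather*}
By \eqref{PhiJ} and Lemma \ref{min},
\begin{equation}\label{upper}
\limsup F_\ep\le\min\Phi_\nu-\gamma\sqrt r .
\end{equation}
From now on $v$ has the law $P_\nu$. The bracket in \eqref{var} is at least $\frac18\|v\|_4^4-C$. Hence $F_\ep$ is bounded, $\tn v\le C$ and $H(P_\nu|\mu_r)\le CN$.

\emph{Step 2: lower bound.} Take $\F$, $m$ and $\zeta$ from Lemma \ref{dec}, and set
\[
\rho_\ep=S(m^2),\qquad n_\ep=Sn_\zeta,\qquad \cE_\ep=N^{-1}\E H(\zeta|\mu_r^c).
\]
The two fields are nonnegative, and $\rho_\ep+n_\ep=\E[S(v^2)|\F]$. By \eqref{Q}, \eqref{d2} and Jensen's inequality,
\begin{align*}
\tn v^4=\E Q(v)+3\E\|S(v^2)\|^2&\ge\E Q(m)+3\E\|\rho_\ep+n_\ep\|^2-o(1)\\
&=\tn m^4+\E\av{6\rho_\ep n_\ep+3n_\ep^2}-o(1).
\end{align*}
Inserting this and \eqref{d3} into \eqref{var} gives
\begin{equation}\label{lower}
F_\ep\ge\cE_\ep+\frac14\tn m^4+\E\Big\langle\frac32\rho_\ep n_\ep+\frac34n_\ep^2-\frac\nu2\rho_\ep-\frac{\nu+r}2n_\ep\Big\rangle-o(1).
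\end{equation}

The variables $\rho_\ep(X)$ and $n_\ep(X)$ are bounded in mean square, and $\cE_\ep$ is bounded by \eqref{d3}. Given any sequence $\ep\to0$, pass to a subsequence along which $F_\ep\to F$, $\cE_\ep\to\cE$, $(\rho_\ep(X),n_\ep(X))\to(\rho,n)$ in law, and Lemma \ref{local} applies. Lemma \ref{GT} gives $\cE\ge\E J_b(n)$ for every $b$, and so $\cE\ge\E J(n)$. In particular $n>0$ almost surely.

We pass to the limit in \eqref{lower}. We use \eqref{kurt} for the quartic term, Fatou's lemma for the quadratic terms, and uniform integrability for the linear ones. By \eqref{PhiJ} the result is
\begin{equation}\label{final}
F+\gamma\sqrt r\ge\E\Phi_\nu(\rho,n)+\big[\cE-\E J(n)\big]+\frac14\Big[\E U(0)^4-\frac32\E\rho^2\Big].
\end{equation}
Both brackets are nonnegative. Hence $F+\gamma\sqrt r\ge\min\Phi_\nu$. With \eqref{upper} and Lemma \ref{min}, this proves (i).

\emph{Step 3: concentration.} Let $\nu\ne\nu_c$ and $w=\rho_*+n_*$. For small fixed $\kappa\in\R$, part (i) and Lemma \ref{min} give
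\[
\E\,e^{N\kappa(\|v\|^2-w)/2}=e^{-N\kappa w/2}\,\frac{Z_r(\nu+\kappa)}{Z_r(\nu)}\le e^{N(C\kappa^2+o(1))}.
\]
Chebyshev's inequality, with both signs of $\kappa$ and $|\kappa|$ small compared with $\delta$, proves the estimate in (ii). The jumps were computed in Lemma \ref{min}.

\emph{Step 4: local limit.} Let $\nu\ne\nu_c$ and return to the subsequence of Step 2. The left-hand side of \eqref{final} equals $\min\Phi_\nu$. So both brackets vanish, and $(\rho,n)=(\rho_*,n_*)$ almost surely, because the minimizer is unique. Therefore
\[
\cE=J(n_*)=0,\qquad \E U(0)^2=\rho_*,\qquad \E U(0)^4=\tfrac32\rho_*^2 .
\]
By Lemma \ref{roll}, $U$ has the law of $\sqrt{2\rho_*}\cos(\theta\cdot x+\varphi)$.

The covariance of $\mu_r^c$ is at most $(Nr)^{-1}\mathrm{Id}$. We apply (T2) conditionally on $\F$, with a measurable choice of optimal couplings. This gives a field $g$ whose conditional law given $\F$ is $\mu_r^c$, and
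\[
\E\|v-m-g\|^2\le2\cE_\ep/r\longrightarrow0 .
\]
Since $\mu_r^c$ is translation invariant, $g(X+\cdot)$ has the law $\mu_r^c$ and is independent of $\Pc m(X+\cdot)$. Its spectral measure is supported in $\{|k|\le2\}$ and converges weakly to $n_*\us$, by Lemma \ref{count} and \eqref{tail}. So $g(X+\cdot)\to\sqrt{n_*}\,B$ in law in $C^\infty(\R^d)$.

Together with \eqref{d1}, this shows that $v(X+\cdot)\to U+\sqrt{n_*}\,B$ in law in $L^2_{\rm loc}$, with $U$ and $B$ independent. The field $v(X+\cdot)$ has the same law as $v$. For $\nu<\nu_c$ we have $U=0$, so the limit does not depend on the subsequence. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{AE}]
The field $g(T)$ is centered, stationary and Gaussian, with $\E|\hat g(T,k)|^2=N^{-1}q(T,\lambda_k)$. By Lemma \ref{count} its spectral measure $\omega_\ep$ converges weakly to $n(T)\us$. Its variance $\bar n_\ep(T)$ converges to $n(T)$ and is bounded on $[0,T_0]$.

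Put $m=a\cos\psi$ and $w=m+g$. The noise cancels in $\mathcal R=v-w$, and \eqref{cubic} and \eqref{amp} give
\[
\partial_T\mathcal R=-\A\mathcal R+\nu\mathcal R-(v^3-w^3)-\mathrm{Res},\qquad \mathrm{Res}=\lambda_{k_\ep}m+3(\bar n_\ep-n)w+R(\bar n_\ep).
\]
Since $(v^3-w^3)(v-w)\ge0$, Young's inequality gives
\[
\frac12\frac d{dT}\|\mathcal R\|^2\le(\nu+1)\|\mathcal R\|^2+\frac14\|(\A+1)^{-1/2}\mathrm{Res}\|^2 .
\]
Moreover $\E\|\mathrm{Res}\|^2\le C$ on $[0,T_0]$. By Gronwall's lemma and dominated convergence, it suffices to show $\E\|(\A+1)^{-1/2}\mathrm{Res}\|^2\to0$ for each fixed $T$. This is clear for the first two terms of $\mathrm{Res}$.

The term $R(\bar n_\ep)$ is a linear combination, with bounded coefficients, of the fields $g^{:p:}e^{\pm i(3-p)\psi}$ for $p=0,1,2,3$. Here $g^{:p:}$ is the $p$-th Wick power, whose spectral measure is the convolution power $p!\,\omega_\ep^{*p}$. We may assume that $\pm k_\ep\to\theta\in\Sp$. The function $k\mapsto(1+\lambda_k)^{-1}$ is at most one and tends to zero uniformly outside every neighbourhood of $\Sp$. Hence
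\[
\limsup\E\big\|(\A+1)^{-1/2}\big(g^{:p:}e^{\pm i(3-p)\psi}\big)\big\|^2\le C\,\big(\us^{*p}*\delta_{(3-p)\theta}\big)(\Sp).
\]
For $p=0$ the right-hand side vanishes because $3\theta\notin\Sp$. For $p\ge1$, property \eqref{sphere} shows that it equals $C\,(\us^{*(p-1)}*\delta_{(3-p)\theta})(\{0\})$. This is zero for $p=1$ because $2\theta\ne0$, and for $p=2,3$ because $\us$ has no atoms.
\end{proof}

\section{Examples and applications}

The planar equation is the model for Rayleigh--B\'enard convection. Here $\gamma=\sigma^2/8$ and $\nu_c\approx1.056\,\sigma^{4/3}$. The three-dimensional equation is a model for lamellar ordering in symmetric diblock copolymers. Here $\gamma=\sigma^2/(8\pi)$ and $\nu_c\approx0.492\,\sigma^{4/3}$. In both cases the two phases at the threshold have the following values.
\begin{center}
\begin{tabular}{l|ccc}
 & $\rho_*/\nu_c$ & $n_*/\nu_c$ & $(\rho_*+n_*)/\nu_c$\\ \hline
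just below $\nu_c$ & $0$ & $0.366$ & $0.366$\\
just above $\nu_c$ & $0.348$ & $0.159$ & $0.507$
\end{tabular}
\end{center}
The limiting mean square thus jumps by about $38\%$, whatever the dimension and the value of $\sigma$. For $0<\nu<\nu_c$ the local limit contains no roll, although the zero solution of the deterministic equation is unstable.

The amplitude equation explains what has happened to the pitchfork. The equilibria of \eqref{amp} have $q=1/(\lambda-h)$ with $h=-\gamma^2/n^2$. They correspond exactly to the critical points of $(a,n)\mapsto\Phi_\nu(a^2/2,n)$. At the equilibrium with $a=0$, the growth rate of a small roll is
\[
\nu-3n_0=-\gamma^2/n_0^2<0\qquad\text{for every }\nu\in\R .
\]
The random wave absorbs the linear instability, and no rolls branch off. Equilibria with $a\ne0$ are instead created in a fold at
\[
\nu_s=3\cdot2^{-2/3}(3\gamma)^{2/3}\approx1.890\,(3\gamma)^{2/3}<\nu_c .
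\]
For $\nu\ge\nu_s$, Theorem \ref{AE} shows that both the disordered state and the roll state persist in \eqref{SH} up to time $T_0\ep^{-2}$, for any fixed $T_0$. Theorem \ref{MR} decides which of them the invariant measure selects.

\section{Conclusions and future challenges}

For the isotropic Swift--Hohenberg equation in two and three dimensions, weak additive noise changes the type of the bifurcation. It excites a random wave on the whole critical sphere, and the variance of this wave enters the amplitude equation. The Hartree approximation becomes exact as $\ep\to0$, and rolls appear discontinuously at $\nu_c$.

Several questions remain. Our proof gives no rate of convergence, and it does not decide whether the infinite-volume free energy has a kink at fixed small $\ep$. The description of the ordered phase is local. It does not determine the law of the direction $\theta$, nor the distance over which the rolls stay aligned. The time needed to nucleate rolls for $\nu>\nu_c$ lies beyond the scale of Theorem \ref{AE}; predictions can be found in \cite{HS}. Finally, we have treated only Gaussian noise. For the $\alpha$-stable noise of \cite{YB} there is no Gibbs formula and the linear solution has infinite variance, so it is open what replaces $\Phi_\nu$.

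\end{document}
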